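\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{conventions}[equation]{Conventions}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbf Q}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Qb}{\overline{\mathbf Q}}
\newcommand{\Xb}{\overline X}
\newcommand{\R}{\mathrm R}
\newcommand{\sT}{\mathcal T}
\newcommand{\sF}{\mathcal F}
\newcommand{\sG}{\mathcal G}
\newcommand{\sM}{\mathcal M}
\newcommand{\sV}{\mathcal V}
\newcommand{\sC}{\mathcal C}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Gmot}{G_{\mathrm{mot}}}

\begin{document}
\title{On rigidity of the Hodge and $\ell$-adic realizations}
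\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a natural endomorphism of the rational cohomology $H^n$ of algebraic varieties over $\Qb$ is a scalar if it respects mixed Hodge structures. The same holds for $\ell$-adic cohomology and the Galois action. More generally, the multiples of the cup product are the only such multilinear operations that do not raise degree. Thus the Hodge and Tate conjectures hold for these operations.

We deduce that the Mumford--Tate group and the $\ell$-adic monodromy group have trivial centralizer in Nori's motivic Galois group, and that the latter has trivial center. The proof reduces to dimension $0$ by means of a non-splitting theorem for hyperplane sections. In the Hodge case this theorem uses Diophantine properties of $G$-functions.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The rational cohomology of algebraic varieties, unlike that of topological spaces, has a large group of natural symmetries. For an algebraically closed field $k\subset\C$, this is Nori's motivic Galois group $\Gmot(k)$ \cite{HMS}. The standard realizations define two subgroups:
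\begin{itemize}
\item Hodge: the Mumford--Tate group $\mathrm{MT}(k)\subset\Gmot(k)$, which records the mixed Hodge structures of all $k$-varieties;
\item $\ell$-adic: the monodromy group $G_\ell(k)\subset\Gmot(k)_{\Q_\ell}$, which records the Galois actions over large finitely generated subfields of $k$.
\end{itemize}
The Hodge and Tate conjectures for mixed motives predict that both inclusions are equalities. In particular, a natural operation on cohomology that respects Hodge structures or Galois actions should be motivic. Two questions arise. Can this consequence be proved? And which operations are motivic; for instance, what is the center of $\Gmot(k)$?

We answer both questions for operations that do not raise degree. The first theorem concerns cohomology groups in fixed degrees. It assumes no compatibility with products, correspondences or families, and no lift to the level of complexes.

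\begin{theorem}\label{intro1}
Let $k\subset\C$ be algebraically closed. Let $r\geq1$ and $m\leq n_1+\dots+n_r$. Let
$$
\mu_X:\quad H^{n_1}(X,\Lambda)\otimes\dots\otimes H^{n_r}(X,\Lambda)\to H^m(X,\Lambda)
$$
be linear maps, natural in the quasi-projective $k$-variety $X$. Assume one of the following:
\begin{enumerate}
\item[(H)] $\Lambda=\Q$, the field $k$ is $\Qb$ or is uncountable, and every $\mu_X$ is a morphism of mixed Hodge structures;
\item[(T)] $\Lambda=\Q_\ell$, and every $\mu_X$ commutes with the absolute Galois group of some finitely generated field of definition of $X$.
\end{enumerate}
If $m=n_1+\dots+n_r$, then $\mu$ is a constant multiple of the cup product. Otherwise $\mu=0$. In particular, a natural endomorphism of $H^n$ satisfying {\rm(H)} or {\rm(T)} is a scalar.
\end{theorem}

The second theorem is a motivic analog of the fact that the absolute Galois group of a number field has trivial center.

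\begin{theorem}\label{intro2}
Let $k\subset\C$ be algebraically closed.
\begin{enumerate}
\item The centralizer of $G_\ell(k)$ in $\Gmot(k)_{\Q_\ell}$ is trivial.
\item If $k$ is $\Qb$ or is uncountable, the centralizer of $\mathrm{MT}(k)$ in $\Gmot(k)$ is trivial.
\item The group $\Gmot(k)$ has trivial center. The endomorphism ring of the identity functor of Nori motives over $k$ is $\Q$.
\end{enumerate}
\end{theorem}

\begin{remark}
We know of no earlier determination of these centralizers or of the center. The closest results are of three kinds.
\begin{enumerate}
\item Andr\'e \cite{An3} proved that the Mumford--Tate and motivic Galois groups of a $1$-motive agree. This bears on degree $1$. No such equality is known for general varieties in any higher degree.
\item Eskandari--Murty \cite{EM} relate the unipotent radical of the Tannakian group of a given object to extension classes. Here we have to produce enough non-split extensions among all motives.
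\item Li--Mondal \cite{LM} determine the endomorphisms of de Rham cohomology over bases on which $p$ is nilpotent. They work with multiplicative endomorphisms of complexes.
\end{enumerate}
\end{remark}

\begin{remark}
The theorems do not assert that an individual Hodge or Tate class is algebraic. Two cases are also left open. The first is (H) for countable fields $k\neq\Qb$. The second is that of operations raising the degree, which is related to Ayoub's vanishing conjecture \cite[Sec.~3]{Ay}. Section \ref{examples} shows that Theorem \ref{intro1} fails with real coefficients, over $\overline{\mathbf F}_p$, and on the category of smooth projective varieties.
\end{remark}

\subsection{Proof of Theorem \ref{intro1}}
Consider an endomorphism $\eta$ of $H^n$. Algebraic cones and suspensions extend it to pairs and to all degrees $\leq n$. After subtracting a scalar, $\eta$ vanishes on a point. By induction, it vanishes in degrees $<n$.

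Let $X$ be affine of dimension $n$ and let $Y\subset X$ be a hypersurface. The map $H^n(X,Y)\to H^n(X)$ is surjective and its kernel comes from degree $n-1$. Hence $\eta_X$ lifts to a morphism $H^n(X)\to H^n(X,Y)$, for every $Y$. The main step (Theorem \ref{nonsplit}) says that, in a normal crossings situation, a morphism with all these lifts has image in weight $0$. Since $\eta$ kills the weight $0$ part, it must vanish.

The main step has a topological half and an arithmetic half. The first shows that a class whose lift is invariant under the monodromy of $Y$ has weight $0$. For smooth projective varieties this belongs to the classical theory of Lefschetz pencils and normal functions \cite{Ka}, \cite{Zu}. We reach the mixed case by a d\'evissage of perverse sheaves.

The second half finds a hypersurface \emph{defined over $k$} at which every lift has finite monodromy. In case (T) we use Hilbert irreducibility, following Serre \cite{Se} and Terasoma \cite{Te}; see also \cite{An2}. In case (H) with $k=\Qb$, this method is unavailable, since Hodge classes are not known to be Tate classes. We use instead the linear independence of values of $G$-functions, together with an elimination of transcendental constants (Proposition \ref{values}). The use of $G$-functions to control Hodge classes at algebraic points goes back to Andr\'e \cite{An1}, building on Bombieri \cite{Bo}.\footnote{We also recall an announcement by Baldi, Binyamini and Urbanik on the density of Hodge generic algebraic points, obtained with $G$-functions. We have not compared it with Lemma \ref{generic}, which we prove directly and for which we claim no priority.}

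\subsection{Proof of Theorem \ref{intro2}}
An element of a centralizer acts on each Tate twist of each functor $H^n$. By Theorem \ref{intro1} it acts there by a scalar. The Tate motives occur in all these functors in a way that forces the scalars to agree.

\begin{conventions}
The field $k\subset\C$ is algebraically closed. A variety is a reduced quasi-projective $k$-scheme. A pair $(X,Z)$ consists of a variety and a closed subvariety. Cohomology is that of the complex points, and $W$ and $F$ are the weight and Hodge filtrations.
\end{conventions}

\section{Preliminaries}
This section fixes the two realization categories, reduces the cohomology of pairs to a normal crossings situation, and states the results on $G$-functions that we use.

\subsection{Realizations}\label{real}
In case (H), let $\sT$ be the category of graded-polarizable rational mixed Hodge structures. In case (T), an object of $\sT$ is a continuous finite-dimensional $\Q_\ell$-representation of $\Gal(\overline k_0/k_0)$ for some finitely generated $k_0\subset k$. A morphism is a linear map that is equivariant after enlarging $k_0$.

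In both cases $\sT$ is a neutral Tannakian category over $\Lambda$. The groups $H^n(X,Z):=H^n(X,Z;\Lambda)$ are objects of $\sT$; in case (T) we use Artin's comparison theorem. Pullbacks, connecting maps and K\"unneth isomorphisms are morphisms of $\sT$.

We need three facts about weights \cite{De2}, \cite{De3}. The weights of $H^n(X,Z)$ are nonnegative. If $X$ is smooth, those of $H^n(X)$ are at least $n$. Finally, if $M$ is a tensor product of cohomology groups of pairs, then
\begin{equation}\label{weights}
\Hom_{\sT}(M/W_0M,W_0M)=0.
\end{equation}

\subsection{Cohomology of pairs}
\subsubsection{Affine varieties}
We use the following standard results.
\begin{enumerate}
\item (Jouanolou \cite{Jo}) Every variety $X$ admits a torsor $J\to X$ under a vector bundle with $J$ affine.
\item (Artin; see \cite[4.1]{BBD}) If $X$ is affine, then $H^i(X,Z)=0$ for $i>\dim X$. Moreover $H^i_c(X,\sF)=0$ for $i<0$ and every perverse sheaf $\sF$.
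\item (Beilinson, Nori; see \cite[2.5]{HMS}) An affine variety $X$ has a finite filtration by closed subvarieties $X_j$ of dimension $\leq j$ such that $H^i(X_j,X_{j-1})=0$ for $i\neq j$. In particular, $H^n(X)\to H^n(X_n)$ is injective. We call $X_n$ an \emph{$n$-skeleton}.
\end{enumerate}

For a pair $(X,Z)$ with a closed embedding $X\subset\A^N$, define the cone
$$
C(X,Z):=(X\times\{0\})\cup(Z\times\A^1)\cup(\A^N\times\{1\})\subset\A^{N+1}.
$$
Homotopy invariance and excision give isomorphisms, induced by maps of pairs,
\begin{equation}\label{cone}
H^n(X,Z)\simeq H^n(C(X,Z),\A^N\times\{1\})\simeq\ker\bigl(H^n(C(X,Z))\to H^n(\A^N\times\{1\})\bigr).
\end{equation}

\subsubsection{Normal crossings pairs}
Let $\Xb$ be smooth and projective of pure dimension $n$. Let $D+E$ be a reduced divisor on $\Xb$ with strict normal crossings. We call $(X,Z)=(\Xb\setminus E,D\setminus E)$ an \emph{nc-pair} of dimension $n$. For a divisor $Y\subset\Xb$, we write $Z\cup Y$ for $Z\cup(Y\cap X)$. The nc-pair is \emph{full} if $H^n(X,Z\cup Y)\to H^n(X,Z)$ is surjective for every divisor $Y$.

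\begin{lemma}\label{reduction}
Let $n\geq1$. The group $H^n$ of any pair is a subquotient, through maps induced by maps of pairs, of the group $H^n$ of a full nc-pair of dimension $n$.
\end{lemma}
\begin{proof}
Using a Jouanolou torsor, \eqref{cone} and an $n$-skeleton, we reduce to $H^n(V)$ with $V$ affine of dimension $\leq n$. This group is zero if $\dim V<n$, so assume $\dim V=n$. Choose a closed $T\subset V$ of dimension $<n$ such that $U=V\setminus T$ is smooth of pure dimension $n$. By Artin vanishing, $H^n(V,T)\to H^n(V)$ is surjective.

Resolve the closure of $U$ in a projective closure of $V$. This gives an nc-pair $(X,Z)$ and a proper map $p:X\to V$ with $p^{-1}(T)=Z$ that is an isomorphism over $U$. Hence $H^n(V,T)\simeq H^n(X,Z)$.

For a divisor $Y$, the set $T'=T\cup p(Y\cap X)$ is affine of dimension $<n$. So $H^n(T',T)=0$ and $H^n(V,T')\to H^n(V,T)$ is surjective. This map factors through $H^n(X,Z\cup Y)$. Thus $(X,Z)$ is full.
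\end{proof}

\subsection{$G$-functions}
A \emph{$G$-function} is a series $\sum a_iz^i$ with coefficients in a number field that satisfies a nonzero linear differential equation over $\Qb(z)$, and for which the conjugates of $a_i$ and the common denominator of $a_0,\dots,a_i$ grow at most exponentially in $i$. These series form a ring.

\begin{theorem}[Galochkin \cite{Ga}, Chudnovsky--Chudnovsky \cite{CC}]\label{chud}
Let $g_1,\dots,g_q\in\Q[[z]]$ be $G$-functions that are linearly independent over $\Q(z)$. For every sufficiently large integer $b$, the numbers $g_1(1/b),\dots,g_q(1/b)$ are linearly independent over $\Q$.
\end{theorem}

This is usually stated for a solution $(g_i)$ of a first order system such that $1,g_1,\dots,g_q$ are independent. To reduce to that case, complete the $g_i$ to a basis of the span of their derivatives. Then multiply by $\sqrt{1-az}$, where $1/a\in\Q$ is a nonsingular point of the system.

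\begin{theorem}[Andr\'e {\cite[Chs.~II, IV, V]{An1}}]\label{andre}
Consider a system $y'=Ay$ over $\Qb(z)$. Assume that its differential module is an iterated extension of subquotients of Gauss--Manin connections of smooth projective $\Qb(z)$-varieties. Then the coordinates of its solutions in $\Qb[[z]]$ are $G$-functions.
\end{theorem}

We call a $G$-function \emph{ordinary} if it is a coordinate of a solution, with entries in $\Qb[[z]]$, of a regular singular system $y'=Ay$ over $\Qb(z)$ in which $A$ has no pole at $0$. Ordinary $G$-functions form a $\Qb$-vector space. This space is stable under conjugation of the coefficients and under $z\mapsto\theta z$ for $\theta\in\Qb^\times$. Taking traces shows that an ordinary $G$-function with coefficients in a number field $K$ is a $K$-linear combination of ordinary $G$-functions in $\Q[[z]]$.

\section{A non-splitting theorem for hyperplane sections}
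Throughout this section, $(X,Z)=(\Xb\setminus E,D\setminus E)$ is an nc-pair of dimension $n\geq1$. In case (H) we assume that $k$ is $\Qb$ or is uncountable. Our goal is the following result.

\begin{theorem}\label{nonsplit}
Let $\varphi:N\to H^n(X,Z)$ be a morphism of $\sT$. Assume that, for every divisor $Y\subset\Xb$ defined over $k$, it lifts to a morphism $N\to H^n(X,Z\cup Y)$ of $\sT$. Then $\varphi(N)\subset W_0H^n(X,Z)$.
\end{theorem}

Neither $N$ nor $\varphi$ is assumed to be motivic.

\subsection{Monodromy invariants}
In this subsection the coefficients are $\Q$ and we omit Tate twists.

\subsubsection{The family of hyperplane sections}
A \emph{stratum} is a connected component of $\Xb$, or of an intersection of components of $D+E$. Strata are smooth and projective. Choose a projective embedding of $\Xb$ such that, for every stratum $S$ of dimension $m\geq1$ and every hyperplane section $Y$ transversal to $S$,
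\begin{equation}\label{van}
H^{m-1}(S)\to H^{m-1}(S\cap Y)\quad\text{is not surjective.}
\end{equation}
The $d$-th Veronese embedding has this property for large $d$. Indeed, $|\chi(S\cap Y)|$ grows like $d^m$, while the Betti numbers outside the middle degree do not depend on $d$.

Let $B$ be the open subset of the dual projective space formed by the hyperplanes transversal to all strata. Write $Y_t$ for the section given by $t\in B$, and set $\pi=\pi_1(B(\C))$. The groups
$$
M_t:=H^n(X,Z\cup Y_t)
$$
form a local system $\sM$ on $B$. It maps to the constant local system $M:=H^n(X,Z)$.

Let $\sF$ be a perverse sheaf on $\Xb$, constructible for the stratification given by $D+E$. By Thom's isotopy lemma, the groups $H^0_c(\Xb\setminus Y_t,\sF)$ form a local system $\Phi(\sF)$ on $B$. Since $\Xb\setminus Y_t$ is affine, $\Phi$ is left exact. Let $\sC$ be the class of those $\sF$ for which $\Phi(\sF)^\pi=0$. It is stable under subobjects and extensions.

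\subsubsection{Projective strata}
The next lemma is classical in substance \cite{Ka}, \cite{Zu}.

\begin{lemma}\label{closed}
If $S$ is a stratum of dimension $m\geq1$, then $\Q_S[m]\in\sC$.
\end{lemma}
\begin{proof}
The local system $\Phi(\Q_S[m])$ has stalks $H^m(S,S_t)$, where $S_t=S\cap Y_t$. It extends to the set of all hyperplanes transversal to $S$, and $\pi$ surjects onto the fundamental group of that set. So it suffices to show that there are no invariants over the smooth part of a Lefschetz pencil $(S_t)_{t\in\PP^1}$.

Let $A\subset S$ be the base locus of the pencil. Set
$$
U=\{(x,t)\in S\times\PP^1\mid x\notin S_t\},\qquad q:U\to\PP^1,\qquad \mathcal R=\R^mq_!\Q.
$$
The fibers of $q$ are smooth and affine of dimension $m$, so $\R^iq_!\Q=0$ for $i<m$. Also $U$ is an $\A^1$-bundle over $S\setminus A$. Hence
$$
H^0(\PP^1,\mathcal R)=H^m_c(U)=H^{m-2}_c(S\setminus A)=0.
$$
The last equality follows from Mayer--Vietoris, since $S\setminus A$ is the union of two smooth affine varieties of dimension $m$.

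It remains to see that an invariant section extends over each critical value $s$. Let $f:\widetilde S\to\PP^1$ be the total space of the pencil. There is a distinguished triangle
$$
\R q_!\Q\to\R\Gamma(S,\Q)\otimes\Q_{\PP^1}\to\R f_*\Q
$$
whose middle term is constant. So $\R q_!\Q$ has the same vanishing cycles at $s$ as $\R f_*\Q[-1]$, namely $\Q$ in degree $m$. For $t$ near $s$ we obtain an exact sequence and a Picard--Lefschetz formula:
$$
0\to\mathcal R_s\to\mathcal R_t\xrightarrow{\mathrm{can}}\Q,\qquad T_sx-x=\pm\,\mathrm{can}(x)\,\partial\delta.
$$
Here $T_s$ is the local monodromy, $\delta\in H^{m-1}(S_t)$ is the vanishing class, and $\partial$ is the connecting map to $H^m(S,S_t)$.

The vanishing classes are conjugate up to sign, and they span a complement of $H^{m-1}(S)$ in $H^{m-1}(S_t)$ \cite[Chs.~2, 3]{Vo}. So \eqref{van} gives $\partial\delta\neq0$. Hence $\mathcal R_s=\mathcal R_t^{T_s}$, and the section extends.
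\end{proof}

\subsubsection{Open strata}
\begin{lemma}\label{curve}
Let $C$ be a stratum of dimension $1$, and let $j:C^\circ\hookrightarrow C$ be the complement of some strata of dimension $0$. Then $\R j_*\Q[1]\in\sC$.
\end{lemma}
\begin{proof}
Let $x\in H^1(C^\circ,C\cap Y_t)$ be invariant and let $c\in C\setminus C^\circ$. A general hyperplane through $c$ is transversal to $C$. Let $t$ describe a small loop near this hyperplane, around the locus of hyperplanes containing $c$. Then one point $y$ of $C\cap Y_t$ turns once around $c$, and the other points describe contractible loops.

This changes $x$ by $\pm\operatorname{Res}_c(x)\,\partial1_y$, where $1_y\in H^0(C\cap Y_t)$ is the characteristic function of $y$. By \eqref{van}, $C\cap Y_t$ has at least two points, so $\partial1_y\neq0$. Thus all residues of $x$ vanish, and $x$ lies in the subspace $H^1(C,C\cap Y_t)$. Now Lemma \ref{closed} gives $x=0$.
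\end{proof}

\begin{lemma}\label{open}
Let $S\not\subset E$ be a stratum of dimension $m\geq1$, and let $j:S\setminus E\hookrightarrow S$ be the inclusion. Then $\sG:=\R j_*\Q[m]\in\sC$.
\end{lemma}
\begin{proof}
Set $\sG_i=(\tau_{\leq i}\R j_*\Q)[m]$. The cone of $\sG_{i-1}\to\sG_i$ is $\bigoplus\Q_{S'}[m-i]$, where $S'$ runs over the strata cut out on $S$ by $i$ components of $E$. So the $\sG_i$ are perverse subsheaves of $\sG$. By Lemma \ref{closed}, $\sG_{m-2}\in\sC$. It remains to treat $\sG'=\sG/\sG_{m-2}$.

Let $\Sigma$ be the finite set of points $S'$ that occur for $i=m$, and let $u:S\setminus\Sigma\hookrightarrow S$. Then $\R u_*u^*\sG'$ is a direct sum of perverse sheaves of the type considered in Lemma \ref{curve}. So it suffices to show that $\sG'\to\R u_*u^*\sG'$ is injective. Its kernel is supported on $\Sigma$. For $c\in\Sigma$, we have the exact sequence
$$
\Hom(\Q_{\{c\}},\sG)\to\Hom(\Q_{\{c\}},\sG')\to\Ext^1(\Q_{\{c\}},\sG_{m-2}).
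$$
The first group vanishes by adjunction, since $c\in E$. The last one vanishes because $\sG_{m-2}$ is an iterated extension of sheaves $\Q_{S'}[s]$ with $s=\dim S'\geq2$, and $H^{s+1}_{\{c\}}(S',\Q)=0$ for such $s$. Hence the kernel is zero.
\end{proof}

\subsubsection{The general case}
\begin{proposition}\label{invariants}
The image of $M_t^\pi\to M$ is contained in $W_0M$.
\end{proposition}
\begin{proof}
Let $j':X\setminus Z\hookrightarrow X$ and $j:X\hookrightarrow\Xb$. Both are affine open immersions, so $\sF=\R j_*j'_!\Q[n]$ is perverse. We have $M=H^0(\Xb,\sF)$. Since $Y_t$ is transversal to the strata, extension by zero along $Y_t$ commutes with $\R j_*$ on these sheaves. Hence $\sM=\Phi(\sF)$.

Let $Z^{(i)}$ be the disjoint union of the $i$-fold intersections of components of $D$, with $E$ removed. Consider the resolution
$$
j'_!\Q\simeq[\Q_X\to\Q_{Z^{(1)}}\to\dots\to\Q_{Z^{(n)}}].
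$$
Its stupid filtration gives a filtration of $\sF$ by perverse subsheaves with quotients $\R j_*\Q_{Z^{(i)}}[n-i]$. The smallest step is $\sF_0=\Q_{Z^{(n)}}$, which has finite support.

By Lemma \ref{open}, $\sF/\sF_0\in\sC$. So $\Phi(\sF)^\pi=\Phi(\sF_0)^\pi$. The image of this space in $M$ lies in the image of $H^0(Z^{(n)})\to H^n(X,Z)$. This last map is a morphism of mixed Hodge structures whose source has weight $0$.
\end{proof}

\subsection{Values of $G$-functions}
The relations imposed by a Hodge class have transcendental coefficients, so Theorem \ref{chud} does not apply to them directly. However, these coefficients lie in a fixed finite-dimensional $\Q$-vector space. We eliminate them by working at several points at once.

\begin{lemma}\label{products}
Let $f_1,\dots,f_m\in\Q[[z]]$ be ordinary $G$-functions that are linearly independent over $\Q(z)$, and let $s\geq1$. There are positive integers $c_1,\dots,c_s$ such that the $m^s$ products $f_{i_1}(c_1z)\cdots f_{i_s}(c_sz)$ are linearly independent over $\C(z)$.
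\end{lemma}
\begin{proof}
Since the $f_i$ have rational coefficients, they are linearly independent over $\C(z)$. Choose one regular singular system, holomorphic at $0$, with a solution having all the $f_i$ among its coordinates. Let $\Sigma\subset\C^\times$ be its set of finite poles. Choose the $c_j$ so that the sets $\Sigma_j=c_j^{-1}\Sigma$ are pairwise disjoint. Let $K_j$ be the field of meromorphic germs at $0$ generated over $\C(z)$ by the entries of a fundamental matrix evaluated at $c_jz$.

It suffices to show, for each $j$, that the $f_i(c_jz)$ are linearly independent over $K'=\C(z)K_1\cdots K_{j-1}$. Suppose not. Take a relation $\sum_iR_if_i(c_jz)=0$ over $K'$ with as few terms as possible, and with one coefficient equal to $1$. Set $\Sigma'=\Sigma_1\cup\dots\cup\Sigma_{j-1}$. The map
$$
\pi_1(\C\setminus(\Sigma'\cup\Sigma_j),0)\to\pi_1(\C\setminus\Sigma',0)\times\pi_1(\C\setminus\Sigma_j,0)
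$$
is surjective. So we can continue the $R_i$ along any loop of $\C\setminus\Sigma'$ while leaving the $f_i(c_jz)$ unchanged. By minimality, the $R_i$ are invariant under monodromy. Since the singularities are regular, they lie in $\C(z)$ (Schlesinger's theorem \cite[Ch.~5]{PS}). This contradicts the independence of the $f_i$.
\end{proof}

\begin{lemma}\label{elimination}
Let $f_1,\dots,f_m$ be as in Lemma \ref{products}, and let $L\subset\C$ be a finite-dimensional $\Q$-vector space. There are nonzero rational numbers $u$, arbitrarily close to $0$, such that $f_1(u),\dots,f_m(u)$ satisfy no nontrivial linear relation with coefficients in $L$.
\end{lemma}
\begin{proof}
We may assume $L\neq0$. Let $w=(w_1,\dots,w_s)$ be a basis of $L$, written as a row vector. Choose $c_1,\dots,c_s$ by Lemma \ref{products}. For a large integer $b$, set $v_j=(f_i(c_j/b))_i\in\C^m$.

Apply Theorem \ref{chud} to the products in Lemma \ref{products}. It shows that a multilinear form with rational coefficients vanishes at $(v_1,\dots,v_s)$ only if it is zero. The same holds for $(v_1,\dots,v_j)$ with $j\leq s$, as one sees by multiplying the form by a coordinate of each remaining variable.

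Suppose that every $v_j$ satisfies a nontrivial relation over $L$. Then there are nonzero matrices $A_j\in\mathrm M_{s\times m}(\Q)$ with $wA_jv_j=0$. The $s$ vectors $A_jv_j$ lie in the hyperplane $\ker w\subset\C^s$. So there is a least $j$ such that
$$
A_1v_1\wedge\dots\wedge A_jv_j=0.
$$
The multilinear map $(x_1,\dots,x_j)\mapsto A_1x_1\wedge\dots\wedge A_jx_j$ has rational coefficients. It is therefore identically zero. Put $x_i=v_i$ for $i<j$. Since $A_1v_1,\dots,A_{j-1}v_{j-1}$ are independent, the image of $A_j$ lies in their span. Hence $wA_j=0$. This is impossible, because the $w_i$ are independent over $\Q$ and $A_j\neq0$.

Thus, for every large $b$, one of the numbers $u=c_j/b$ has the required property.
\end{proof}

\begin{proposition}\label{values}
Let $\sV$ be a finite-dimensional $\Q$-subspace of the $\C$-span of the ordinary $G$-functions. There are algebraic numbers $t$, arbitrarily close to $0$, such that evaluation at $t$ is injective on $\sV$.
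\end{proposition}
\begin{proof}
The space $\sV$ lies in the $\C$-span of finitely many ordinary $G$-functions in $\Q[[z]]$. Let $e_1,\dots,e_m$ be a maximal subset of them that is independent over $\Q(z)$, hence over $\C(z)$. There are a nonzero $q\in\Q[z]$, an integer $d$, and a finite-dimensional $\Q$-space $L_0\subset\C$ with the following property. Every $h\in\sV$ satisfies
$$
qh=\sum_iP_ie_i,
$$
where the $P_i$ are polynomials of degree $<d$ with coefficients in $L_0$.

The field $\Q(L_0)$ is finitely generated, so we can choose $\theta\in\Qb^\times$ of degree $\geq d$ over it. Write
$$
e_i(\theta z)=\sum_lA_{il}(z)f_l(z),\qquad A_{il}\in\Q(\theta)(z),
$$
where the $f_l\in\Q[[z]]$ are ordinary $G$-functions that are independent over $\Q(z)$. The matrix $A(z)$ has rank $m$.

Apply Lemma \ref{elimination} to the $f_l$ and to the $\Q(\theta)$-span $L$ of $L_0$. Take $u$ so small that all our series converge, that $q(\theta u)\neq0$, and that $A(u)$ is defined and of rank $m$. Set $t=\theta u$. If $h(t)=0$, then
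$$
\sum_l\Bigl(\sum_iP_i(t)A_{il}(u)\Bigr)f_l(u)=0.
$$
The coefficients of this relation lie in $L$, so they vanish. As $A(u)$ has rank $m$, we get $P_i(t)=0$ for all $i$. But $t$ has degree $\geq d$ over $\Q(L_0)$. So all the $P_i$ are zero, and $h=0$.
\end{proof}

\subsection{Specialization}
We now find a $k$-point of $B$ at which every morphism $N\to M_t$ has finite monodromy. The group $\pi$ acts on $\Hom_\Lambda(N,M_t)$ through its action on $M_t$.

\subsubsection{The $\ell$-adic case}
The following argument is that of \cite[10.6]{Se} and \cite{Te}.

\begin{lemma}\label{hilbert}
In case {\rm(T)}, for every $N\in\sT$ there is a point $t\in B(k)$ such that each element of $\Hom_{\sT}(N,M_t)$ has a finite $\pi$-orbit.
\end{lemma}
\begin{proof}
Choose a finitely generated field $k_0\subset k$ over which $N$ and the geometric data are defined. Then $\sM$ is a lisse $\Q_\ell$-sheaf on $B_{k_0}$. Let $\Gamma$ be the image of $\pi_1^{\text{\rm\'et}}(B_{k_0})$ in its action on $N\oplus\sM$. It is a compact $\ell$-adic Lie group, so its Frattini subgroup is open.

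The field $k_0$ is Hilbertian and $B_{k_0}$ is open in a projective space. Hence there is $t\in B(k_0)$ whose decomposition group surjects onto the Frattini quotient of $\Gamma$, and therefore onto $\Gamma$. A morphism $N\to M_t$ of $\sT$ is fixed by an open subgroup of $\Gal(\overline k_0/k_0)$. So its $\Gamma$-orbit is finite. Finally, $\pi$ acts through $\Gamma$ and acts trivially on $N$.
\end{proof}

\subsubsection{The Hodge case}
\begin{lemma}\label{generic}
In case {\rm(H)}, for every $N\in\sT$ there is a point $t\in B(k)$ such that each element of $\Hom_{\sT}(N,M_t)$ has a finite $\pi$-orbit.
\end{lemma}
\begin{proof}
Intersect $B$ with a general affine line defined over $k$. We obtain a curve $B_1\subset\A^1$ whose fundamental group surjects onto $\pi$. Choose the coordinate $z$ so that $0\in B_1$. The local system $\sM$ underlies a graded-polarizable variation of mixed Hodge structure on $B_1$.

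Call $\lambda\in\Hom_\Q(N,M_t)$ \emph{persistent} if its parallel transports along all paths in $B_1$ are morphisms of mixed Hodge structures. By analytic continuation it is enough to check this near $t$.

The persistent maps form a local system. Through $\lambda\mapsto\operatorname{gr}^W\lambda$, it embeds in the $(0,0)$-part of the polarized variation
$$
\bigoplus_w\Hom(\operatorname{gr}^W_wN,\operatorname{gr}^W_w\sM).
$$
Its monodromy preserves a lattice and a definite form, so it is finite. It therefore suffices to find $t\in B_1(k)$ at which every morphism of mixed Hodge structures $N\to M_t$ is persistent.

On the universal cover of $B_1$ there are countably many flat rational maps $N\to\sM$. The filtration $W$ is flat and $F$ is holomorphic. So a map that is not persistent is a morphism of mixed Hodge structures only on a discrete set. This finishes the proof if $k$ is uncountable.

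Now let $k=\Qb$. The bundle $\sM\otimes\mathcal O$, its Hodge filtration and its connection are defined over $\Qb$. They come from the hypercohomology of the complexes
$$
\Omega^\bullet_{\Xb}\bigl(\log(D+E+Y_t)\bigr)(-D-Y_t).
$$
The connection has regular singularities \cite{De1}. By the weight spectral sequence, its weight graded pieces are subquotients of sums of Gauss--Manin connections of the smooth projective families $S$ and $S\cap Y_t$, where $S$ runs over the strata.

Fix an algebraic basis of this bundle near $0$, defined over $\Qb$ and adapted to $F$. By Theorem \ref{andre}, the coordinates of a flat section in this basis are $\C$-linear combinations of ordinary $G$-functions. Fix also a basis $(\xi_a)$ of $N_\C$ adapted to $F$.

For $\lambda\in\Hom_\Q(N,M_0)$, let $h_{\lambda,a,i}(z)$ be the coordinates of the flat section through $\lambda(\xi_a)$ on a small disc. They depend $\Q$-linearly on $\lambda$, so they span a finite-dimensional $\Q$-space $\sV$. There is a set $I$ of indices $(a,i)$, independent of $z$ and $\lambda$, such that the transport of $\lambda$ to $z$ respects $F$ if and only if $h_{\lambda,a,i}(z)=0$ for all $(a,i)\in I$.

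By Proposition \ref{values}, there is $t\in\Qb$ in the disc at which evaluation is injective on $\sV$. If $\lambda$ is a morphism of mixed Hodge structures at $t$, then the functions $h_{\lambda,a,i}$ with $(a,i)\in I$ vanish identically. Hence $\lambda$ is persistent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonsplit}]
Choose $t$ by Lemma \ref{hilbert} or Lemma \ref{generic}, and let $\lambda:N\to M_t$ be a lift of $\varphi$ in $\sT$. Its $\pi$-orbit is finite. Each element of the orbit lifts $\varphi$, because $\pi$ acts trivially on $M$. So the average of the orbit is a linear lift of $\varphi$ with values in $M_t^\pi$. We conclude by Proposition \ref{invariants}, tensored with $\Lambda$.
\end{proof}

\section{Classification of natural operations}
We first show that an operation in one degree determines operations on pairs in all lower degrees. We then combine this with Theorem \ref{nonsplit} to prove the two theorems of the introduction.

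\subsection{Extension to pairs}
An \emph{external operation} of type $(n_1,\dots,n_r)$ is an endomorphism in $\sT$ of
$$
H^{n_1}(X_1)\otimes\dots\otimes H^{n_r}(X_r)
$$
that is natural in each variety $X_j$.

\begin{lemma}\label{pairs}
An external operation $\eta$ of type $(n_1,\dots,n_r)$ extends to a system of endomorphisms in $\sT$ of the objects
$$
H^{i_1}(X_1,Z_1)\otimes\dots\otimes H^{i_r}(X_r,Z_r),\qquad 0\leq i_j\leq n_j.
$$
In each variable, this system is natural for maps of pairs and commutes with the connecting maps of triples.
\end{lemma}
\begin{proof}
Each step below transports an endomorphism along maps of pairs or along a suspension isomorphism. These steps can be performed in each variable separately, so we write only one variable.

For an affine pair, choose an embedding $X\subset\A^N$ and define $\eta$ on $H^n(X,Z)$ by \eqref{cone}. The kernel there is stable under $\eta$ by naturality. A map of affine pairs extends to the ambient affine spaces, hence to the cones. This proves naturality. Applied to the identity map, it also proves independence of the embedding.

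For a general pair, pull back to a Jouanolou torsor. Given $X'\to X$ with torsors $J'$ and $J$, the affine variety $J'\times_XJ$ maps to $J$, and it maps to $J'$ by a homotopy equivalence. This again gives naturality and independence of choices. For $Z=\emptyset$ we recover the given operation.

Define $\eta$ in degrees $i<n$ by descending induction, using the suspension isomorphism
$$
H^i(X,Z)\simeq H^{i+1}\bigl((X,Z)\times(\A^1,\{0,1\})\bigr).
$$
For a triple $Z'\subset Z\subset X$, set
$$
T=(X\times\{0\})\cup(Z\times\A^1),\qquad T'=(Z\times\{1\})\cup(Z'\times\A^1).
$$
Up to sign, the connecting map is the composition
\begin{align*}
H^{i-1}(Z,Z')&\simeq H^i\bigl((Z,Z')\times(\A^1,\{0,1\})\bigr)\simeq H^i\bigl(T,(X\times\{0\})\cup T'\bigr)\\
&\to H^i(T,T')\simeq H^i(X,Z).
\end{align*}
The first map is the suspension and the others come from maps of pairs. Hence $\eta$ commutes with it.
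\end{proof}

\subsection{Reduction to dimension $0$}
\begin{proposition}\label{scalar}
Every external operation is a scalar.
\end{proposition}
\begin{proof}
Extend $\eta$ by Lemma \ref{pairs}. When all the $X_j$ are points and all the degrees are $0$, it acts by a scalar. Subtract this scalar from the whole system. We show that $\eta=0$ in multidegree $(i_1,\dots,i_r)$ by induction on $\sum_ji_j$.

The group $H^0(X,Z)$ is detected by restriction to points. So we may take $X_j$ to be a point and $Z_j=\emptyset$ whenever $i_j=0$. This settles the case $\sum_ji_j=0$. By Lemma \ref{reduction}, we may take $(X_j,Z_j)$ to be a full nc-pair of dimension $i_j$ whenever $i_j\geq1$. Set
$$
V_j=H^{i_j}(X_j,Z_j),\qquad V=V_1\otimes\dots\otimes V_r.
$$

Fix $j$ with $i_j\geq1$, and write $V=V_j\otimes P$. For a divisor $Y$, set $V_Y=H^{i_j}(X_j,Z_j\cup Y)$. Fullness gives an exact sequence
$$
H^{i_j-1}(Z_j\cup Y,Z_j)\otimes P\to V_Y\otimes P\to V_j\otimes P\to0.
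$$
By induction, $\eta$ vanishes on the first term. So its action on the middle term factors through a morphism $V_j\otimes P\to V_Y\otimes P$, which lifts $\eta_V$. Thus the morphism $V\otimes P^\vee\to V_j$ adjoint to $\eta_V$ lifts to $V_Y$ for every $Y$. Theorem \ref{nonsplit} gives
$$
\eta(V)\subset W_0V_j\otimes P.
$$
This inclusion is trivially true when $i_j=0$. Intersecting over all $j$, we get
$$
\eta(V)\subset W_0V_1\otimes\dots\otimes W_0V_r=W_0V.
$$

Take again $j$ with $i_j\geq1$. Since $X_j$ is smooth, $W_0H^{i_j}(X_j)=0$. So $W_0V_j$ lies in the image of the connecting map from $H^{i_j-1}(Z_j)$. By induction, $\eta$ kills $W_0V$. Now \eqref{weights} shows that $\eta_V=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro1}]
Apply $\mu$ on $X_1\times\dots\times X_r$ to classes pulled back from the factors. By the K\"unneth formula, we obtain natural morphisms of $\sT$
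$$
\mu_{m_1,\dots,m_r}:\quad\bigotimes_jH^{n_j}(X_j)\to\bigotimes_jH^{m_j}(X_j),\qquad \sum_jm_j=m.
$$
They determine $\mu$ by restriction to the diagonal.

Suppose that $m_j<n_j$ for some $j$. Replace $X_j$ by an $m_j$-skeleton of a Jouanolou torsor. This is injective on $H^{m_j}$ and kills $H^{n_j}$. Hence $\mu_{m_1,\dots,m_r}=0$.

Since $m\leq\sum_jn_j$, the only component that can remain is $\mu_{n_1,\dots,n_r}$, and it occurs only if $m=\sum_jn_j$. It is an external operation, so it is a scalar by Proposition \ref{scalar}. Then $\mu$ is that scalar times the cup product.
\end{proof}

\subsection{The motivic Galois group}
Let $\mathrm{MM}(k)$ be the Tannakian category of Nori motives with rational coefficients. Let $\omega$ be its Betti fiber functor, so that $\Gmot(k)=\operatorname{Aut}^\otimes\omega$. We use the following properties \cite[Chs.~9, 10]{HMS}.
\begin{enumerate}
\item Pairs have motives $H^n(X,Z)$. Maps of pairs and connecting maps induce morphisms of motives, and $H^1(\mathbf G_m)=\Q(-1)$.
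\item Every motive is a subquotient of a finite sum of Tate twists $H^n(X,Z)(a)$.
\item The functor $\omega\otimes\Lambda$ lifts to an exact tensor functor $\rho:\mathrm{MM}(k)\to\sT$.
\end{enumerate}
The functor $\rho$ maps the Tannakian group of $\sT$ to $\Gmot(k)_\Lambda$. By definition, the image is $\mathrm{MT}(k)$ in case (H) and $G_\ell(k)$ in case (T).

\begin{proposition}\label{end}
Every natural endomorphism $\eta$ of $\rho$ is a scalar.
\end{proposition}
\begin{proof}
Twisting does not change the endomorphisms of an object of $\sT$. So, by Theorem \ref{intro1}, $\eta$ acts on $H^n(X)(a)$ by a scalar $c_{n,a}$ that does not depend on $X$. Since $\omega$ is faithful and exact, Jouanolou torsors and \eqref{cone} show that $\eta$ acts by $c_{n,a}$ on $H^n(X,Z)(a)$ as well.

Iterated connecting maps identify $H^0(\mathrm{pt})$ with $H^n$ of the pair $(\A^1,\{0,1\})^n$. Hence $c_{n,a}=c_{0,a}$. The equality $H^1(\mathbf G_m)(a)=\Q(a-1)$ gives $c_{1,a}=c_{0,a-1}$. So all the $c_{n,a}$ agree, and we conclude by property (2).
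\end{proof}

\begin{proof}[Proof of Theorem \ref{intro2}]
Let $R$ be a $\Lambda$-algebra and let $g$ be an $R$-point of the centralizer. It is a natural endomorphism of $\omega\otimes R$ that commutes with the Tannakian group of $\sT$. Applying any $\Lambda$-linear form $R\to\Lambda$ to its matrix entries gives a natural endomorphism of $\rho$. By Proposition \ref{end}, this is a scalar. So $g$ is multiplication by an element of $R$. Since $g$ acts trivially on the unit object, $g=1$. This proves (1) and (2).

The center of $\Gmot(k)_{\Q_\ell}$ lies in the centralizer of $G_\ell(k)$, so it is trivial. An endomorphism of the identity functor induces an endomorphism of $\rho$ in case (T). It is therefore a scalar, and its value on the unit object shows that this scalar is rational. This proves (3).
\end{proof}

\subsection{Examples}\label{examples}
The following operations show that the hypotheses of Theorem \ref{intro1} are needed.
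\begin{enumerate}
\item \emph{Smooth projective varieties.} Polarizable pure Hodge structures form a semisimple category. Let $n\geq1$, and fix a simple Hodge structure occurring in $H^n$ of a smooth projective variety. The projection onto its isotypic component is a Hodge endomorphism of $H^n$. It is natural on smooth projective varieties and is not a scalar.
\item \emph{Real coefficients.} In Deligne's splitting of $H^1(X,\C)$, the subspaces $I^{1,0}\oplus I^{0,1}$ and $I^{0,0}\oplus I^{1,1}$ are real. The projection onto the first is a natural endomorphism of the real mixed Hodge structure $H^1(X,\mathbf R)$. It is not a scalar.
\item \emph{Finite fields.} Let $X$ be a variety over $\overline{\mathbf F}_p$ with a model over $\mathbf F_{p^a}$, and let $\mathrm{Fr}$ be the geometric Frobenius of this model. For $\ell\neq p$, the operator $a^{-1}\log\mathrm{Fr}$ on $H^1(X,\Q_\ell)$ does not depend on the model. It is natural and commutes with the Galois action. It is nonzero for $\mathbf G_m$ and zero for a nodal cubic.
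\end{enumerate}

\end{document}
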